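\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\saw}[1]{(\!(#1)\!)}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\lcm}{lcm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{notation*}{Notation and Conventions}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

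\begin{document}
\title[Summands of the topological concordance group]{Summands of the topological concordance group from $L$--space knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Signatures give integer-valued homomorphisms on the topological concordance group, but they vanish on algebraically slice knots. We construct further homomorphisms from a unique factorization theorem for Casson--Gordon invariants. They show that the iterated torus $L$--space knots, which include all algebraic knots, form a basis of a direct summand, and that the algebraically slice knots contain a summand of infinite rank. Iterating the construction gives a free summand of infinite rank in every term of the solvable filtration.
\end{abstract}

\maketitle

\section{Introduction}

Homomorphisms to the integers are among the most useful tools for studying knot concordance. Litherland \cite{lith1} used the jumps of the signature function to prove that torus knots are independent. Livingston \cite{liv3} and Allen \cite{allen} combined these jumps with homomorphisms from Heegaard Floer theory to restrict the sums and differences of torus knots that can be concordant to an $L$--space knot. A homomorphism does more than obstruct a concordance: it splits off a direct summand, and it limits the divisibility of every class that it detects.

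In the topological concordance group $\cC$, signatures vanish on the subgroup $\cA$ of algebraically slice knots. Casson and Gordon \cite{cg} showed that $\cA$ is nontrivial, and Jiang \cite{jiang} that it has infinite rank. So does every term $\cF_k$ of the solvable filtration \cite{cot1,ct,chl}. The obstructions behind these results depend on a choice of metabolizer, and they produce subgroups rather than summands. In the smooth category, Floer theory supplies summands of algebraically slice knots \cite{liv1,hom2}, but its invariants do not descend to $\cC$. To our knowledge, it has remained open whether $\cA$ admits any nonzero homomorphism to $\Z$; see \cite{liv2} for the problem of describing $\cA$.

The $L$--space knots provide a test for any new homomorphism. Let $\cL$ be the set of nontrivial iterated torus knots that are $L$--space knots. It contains the algebraic knots, and Rudolph \cite{rudolph} asked how independent these are. Signatures cannot answer this, because some combinations of them are algebraically slice \cite{lm}. Hedden--Kirk--Livingston \cite{hkl} and Conway--Kim--Politarczyk \cite{ckp} proved the independence of certain families with Casson--Gordon theory. We show that all of $\cC$ retracts onto the span of $\cL$.

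\begin{theorem}\label{main}
The knots in $\cL$ form a basis of a direct summand of $\cC$. That is, there are homomorphisms $\varphi_K\colon\cC\to\Z$ for $K\in\cL$, only finitely many of which are nonzero on any given knot, such that $\varphi_K(K)=1$ and $\varphi_K(J)=0$ for all other $J\in\cL$.
\end{theorem}

\begin{corollary}\label{algslice}
The group $\cC$ has a direct summand isomorphic to $\Z^\infty$ that consists of algebraically slice knots.
\end{corollary}

\noindent Both statements pass to the smooth concordance group by composition. They constrain arbitrary knots: if a multiple $nJ$ of any knot is concordant to a linear combination of knots in $\cL$, then $n$ divides every coefficient.

Following Gilmer \cite{gilmer}, we regard a linking form together with its Casson--Gordon invariants as an element of a Witt group. The proof has two further ingredients:
\begin{itemize}
\item a unique factorization theorem, which shows that this Witt group is free modulo torsion and identifies a basis;
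\item a computation of the factors that occur for knots in $\cL$.
\end{itemize}
The factorization theorem can also be applied repeatedly, along a tower of covers.

\begin{theorem}\label{deep}
For every $k\geq1$ there is a homomorphism from $\cC$ to a free abelian group under which the image of $\cF_k$ has infinite rank. In particular, $\cF_k$ has a direct summand isomorphic to $\Z^\infty$.
\end{theorem}

\noindent Our computations do not cover hyperbolic $L$--space knots, but we expect the following.

\begin{conjecture}
The nontrivial $L$--space knots form a basis of a direct summand of $\cC$.
\end{conjecture}

\begin{notation*}
Slice disks are locally flat. Characters take values in $\R/\Z$, and $e(y)=e^{2\pi iy}$. The sawtooth function $\saw{y}$ equals $y-\lfloor y\rfloor-\frac12$ for $y\notin\Z$ and $0$ for $y\in\Z$. The $r$--part of an integer is the largest power of the prime $r$ dividing it. The Levine--Tristram signature at $e(\theta)$ is $\sigma_K(\theta)$, with the sign for which $\sigma_{T(p,q)}$ jumps by $-2$ at $1/pq$.
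\end{notation*}

\section{Preliminaries}

Let $C_{p,q}(J)$ be the $(p,q)$--cable of $J$, with winding number $p$. For positive $p$ and $q$ its genus satisfies
\begin{equation}\label{genus}
2g(C_{p,q}(J))=2p\,g(J)+(p-1)(q-1).
\end{equation}
By Hedden \cite{hedden} and Hom \cite{hom1}, $\cL$ consists of the knots $K=K_1$, where $K_i=C_{p_i,q_i}(K_{i+1})$ for $1\leq i\leq n$, the knot $K_{n+1}$ is the unknot $U$, and
\begin{equation}\label{lspace}
2\leq p_i<q_i,\qquad \gcd(p_i,q_i)=1,\qquad q_i\geq p_i\,(2g(K_{i+1})-1).
\end{equation}
Thus $(p_1,q_1)$ is the outermost pair. We index $\cL$ by these sequences of pairs.

A \emph{decorated form} over a complex vector space $E$ is a triple $X=(V,b,\tau)$. Here $V$ is a finite abelian group, $b\colon V\times V\to\Q/\Z$ is a nonsingular bilinear form, and $\tau\colon V\to E$ is any function with $\tau(0)=0$. The forms are either all symmetric or, in Section \ref{sec:deep}, all skew-symmetric. Sums are orthogonal sums, decorated by $\tau(x)+\tau'(x')$, and $-X=(V,-b,-\tau)$. A \emph{metabolizer} is a subgroup $L=L^\perp$. We call $X$ \emph{metabolic} if $\tau$ vanishes on some metabolizer.

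For a closed oriented $3$--manifold $Y$ and a character $\alpha$ of $H_1(Y)$, let $\rho(Y,\alpha)$ be the Atiyah--Patodi--Singer invariant \cite{aps}. It equals $\sign_\alpha Z-\sign Z$ whenever $(Y,\alpha)$ bounds a compact oriented topological $4$--manifold $Z$. Given $\phi\in H^1(Y;\Z)$ and a character $\chi$ of finite order, $\theta\mapsto\rho(Y,\chi+\theta\phi)$ is a step function. Let $j(Y,\chi)(\theta)$ be half of its jump at $\theta$. This defines an element of the space $E_0$ of finitely supported functions $\R/\Z\to\C$. For the zero surgery $M(K)$ and $\chi=0$, the step function is $\sigma_K$. We write $j_K$ for its half-jump function, which is integer-valued.

Fix distinct primes $\ell$ and $r$. Let $\Sigma_\ell(K)$ be the $\ell$--fold branched cover of $K$, and let $M_\ell(K)$ be the $\ell$--fold cyclic cover of $M(K)$. The group $H_1(\Sigma_\ell(K))$ is finite, and Seifert's presentation shows that it is generated by $2g(K)$ elements \cite{rolfsen}. We have $H_1(M_\ell(K))=H_1(\Sigma_\ell(K))\oplus\Z$, where $\Z$ is generated by the preimage of a meridian. Let $\phi$ be the projection to $\Z$. Let $V$ be the $r$--primary part of $H_1(\Sigma_\ell(K))$, and define
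$$X_{\ell,r}(K)=(V,\lk,\tau_K),\qquad \tau_K(x)=j(M_\ell(K),\lk(x,\cdot))-j(M_\ell(K),0).$$
The step functions involved are the signature functions of the Casson--Gordon invariants of $K$. In this notation the two basic theorems about them read as follows; see \cite{hkl} for the locally flat setting.

\begin{theorem}[\cite{cg,gilmer}]\label{cg}
If $K$ is slice, then $X_{\ell,r}(K)$ is metabolic.
\end{theorem}

\begin{theorem}[\cite{lith1,lith2}]\label{sat}
Let $S$ be a satellite of $J$ with pattern knot $T\subset S^3$, axis $\eta$, and winding number $p>0$.
\begin{itemize}
\item[(a)] $j_S(\theta)=j_T(\theta)+j_J(p\theta)$.
\item[(b)] If $\ell\nmid p$, then $X_{\ell,r}(S)$ is the sum of $X_{\ell,r}(T)$ and the form obtained from $X_{\ell,r}(J)$ by substituting $p\theta$ for $\theta$. In particular, $X_{\ell,r}$ is additive under connected sum.
\item[(c)] If $p=\ell u$, then $\Sigma_\ell(S)$ and $\Sigma_\ell(T)$ have the same linking form. If $\eta_1,\dots,\eta_\ell$ are the lifts of $\eta$, then
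$$\tau_S(x)(\theta)=\tau_T(x)(\theta)+\sum_{i=1}^{\ell}\big(j_J(\lk(x,\eta_i)+u\theta)-j_J(u\theta)\big).$$
\end{itemize}
\end{theorem}

A related formula holds in any $Y$ \cite{lith2}. If $Y'$ is obtained by infection, that is, by replacing a tubular neighborhood of a curve $\eta$ with the exterior of $J$, then
\begin{equation}\label{infect}
\rho(Y',\alpha)=\rho(Y,\alpha)+\sigma_J(\alpha(\eta)),
\end{equation}
provided that $e(\alpha(\eta))$ is not a root of the Alexander polynomial of $J$.

We also need the classical formula for Seifert manifolds.

\begin{theorem}[\cite{neumann,aps}]\label{seifert}
Let $Y$ be a closed oriented Seifert manifold over an oriented base, with regular fiber $h$, and let $\phi$ be primitive with $\phi(h)>0$. Write the complement of some fibered solid tori as $B\times S^1$, and let $d_1,\dots,d_s$ be the oriented boundary curves of $B\times\{1\}$. Put $\alpha=\chi+\theta\phi$. Then $j(Y,\chi)(\theta)=0$ unless $\alpha(h)=0$, in which case
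$$j(Y,\chi)(\theta)=2\epsilon\sum_{i=1}^s\saw{\alpha(d_i)}.$$
The sign $\epsilon=\pm1$ depends only on orientation conventions.
\end{theorem}

\noindent Indeed, $Y$ fibers over the circle with periodic monodromy. Up to a universal sign, the half-jump is the signature of the invariant part of the $\alpha$--twisted first cohomology of the fiber surface \cite{neumann}. That part vanishes unless $\alpha(h)=0$. Its signature is then the twisted signature of $B$, which the $G$--signature theorem evaluates as above.

\section{Proof of the main theorem}

We first determine the Witt group of decorated forms, and then locate the knots of $\cL$ in it.

Call a subgroup $I\subset V$ \emph{reducing} if $I\subset I^\perp$ and $\tau(x+i)=\tau(x)$ for all $x\in I^\perp$ and $i\in I$. In that case $I^\perp/I$ is a decorated form, and its reducing subgroups correspond to the reducing subgroups of $V$ containing $I$. A form is \emph{reduced} if its only reducing subgroup is $0$.

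\begin{proposition}\label{reduce}
The reduced form $I^\perp/I$ is the same, up to isomorphism, for every maximal reducing subgroup $I$.
\end{proposition}

\begin{proof}
Let $I$ and $J$ be maximal. The subgroup $I'=I+(J\cap I^\perp)$ is isotropic, and
$$I'^\perp=I^\perp\cap(J^\perp+I)=I+(I^\perp\cap J^\perp).$$
For $i\in I$, $y\in I^\perp\cap J^\perp$ and $z\in J\cap I^\perp$, we have
$$\tau(i+y+z)=\tau(y+z)=\tau(y)=\tau(i+y).$$
So $I'$ is reducing, and $I'=I$. Thus $J\cap I^\perp\subset I$, and by symmetry $I\cap J^\perp\subset J$. The first display now identifies $I^\perp/I$, as a decorated form, with $(I^\perp\cap J^\perp)/(I\cap J)$. This is symmetric in $I$ and $J$.
\end{proof}

It follows that the isomorphism classes of reduced forms make up an abelian group $\cW(E)$, where one adds and then reduces. The inverse of $X$ is $-X$, since the decoration of $X\oplus-X$ vanishes on the diagonal. Every form has a class in $\cW(E)$, and this class is zero exactly when the form is metabolic. By Theorems \ref{cg} and \ref{sat}(b), $X_{\ell,r}$ induces a homomorphism $\cC\to\cW(E_0)$.

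To factor a form, expand its decoration in characters:
$$\tau(x)=\sum_{\xi\in V}w(\xi)\,e(b(x,\xi)),\qquad w(\xi)\in E.$$
We call $w(\xi)$ the \emph{weight} of $\xi$. The \emph{support} $S$ is the set of nonzero $\xi$ of nonzero weight. Since $\tau(0)=0$,
\begin{equation}\label{expand}
\tau(x)=\sum_{\xi\in S}w(\xi)\big(e(b(x,\xi))-1\big).
\end{equation}
Hence an orthogonal splitting of $V$ is a splitting of decorated forms exactly when each element of $S$ lies in one of the summands. If $I$ is isotropic, the characters of $I^\perp$ are indexed by $V/I$, and those trivial on $I$ by $I^\perp/I$. This gives a criterion:
\begin{equation}\label{criterion}
I\text{ is reducing}\iff\text{every coset of $I$ outside $I^\perp$ has total weight zero.}
\end{equation}

Make $S$ into a graph by joining $\xi$ to $\xi'$ when $b(\xi,\xi')\neq0$, as in Kneser's treatment of definite lattices \cite{kneser}. A form is \emph{plain} if $\tau=0$. It is \emph{prime} if it is reduced and $S$ is nonempty, connected, and generates $V$.

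\begin{proposition}\label{factor}
Every reduced form is uniquely the sum of a reduced plain form and prime forms. Conversely, such a sum is reduced unless one of its prime summands is isomorphic to the negative of another.
\end{proposition}

\begin{corollary}\label{structure}
The group $\cW(E)$ is the direct sum of the Witt group of plain forms, a copy of $\Z$ for each pair $\{P,-P\}$ of nonisomorphic primes, and a copy of $\Z/2$ for each prime $P\cong-P$. In particular, $\cW(E)$ is free modulo torsion.
\end{corollary}

\begin{proof}[Proof of Proposition \ref{factor}]
Let $X=(V,b,\tau)$ be reduced, and let $H$ be generated by its support $S$. By \eqref{criterion}, $H\cap H^\perp$ is reducing, so it is zero and $V=H\oplus H^\perp$. The components of $S$ generate mutually orthogonal subgroups. Their radicals lie in $H\cap H^\perp=0$, so $H$ is their direct sum. By \eqref{expand} this splits $X$, with plain summand $H^\perp$. A summand of a reduced form is reduced, so the other summands are prime. Any such splitting is determined by the components of $S$, which gives uniqueness.

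For the converse we use induction on the number of primes. It suffices to show that if $X$ is reduced, $P=(V',b',\tau')$ is prime, and $X\oplus P$ has a reducing subgroup $I\neq0$, then $X$ has a summand isomorphic to $-P$.

The projection of $I^\perp$ to $V$ is the orthogonal complement of $I\cap V$ in $V$. It follows from the definition that $I\cap V$ is reducing for $X$, so $I\cap V=0$. Likewise $I\cap V'=0$. Thus $I$ is the graph of an isomorphism between nonzero subgroups $A\subset V$ and $A'\subset V'$.

If $\xi\in S$ is not in $A$, its coset modulo $I$ contains no other element of $V\cup V'$. The coset therefore has nonzero total weight, and \eqref{criterion} shows that $\xi$ is orthogonal to $A$. The same applies to the support $S'$ of $P$, so
$$S\subset A\cup A^\perp,\qquad S'\subset A'\cup A'^\perp.$$
Since $S'$ generates $V'$, some element of $S'$ is not orthogonal to $A'$, and so lies in $A'$. For the same reason, every neighbor of a vertex in $A'$ lies in $A'$. As $S'$ is connected, $A'=V'$.

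Both the bilinear form and the decoration of $X\oplus P$ vanish on $I$. Hence the restriction of $X$ to $A$ is isomorphic to $-P$. In particular $V=A\oplus A^\perp$, and this splits $X$ because $S\subset A\cup A^\perp$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{structure}]
Proposition \ref{factor} lists each element of $\cW(E)$ exactly once in the required form. The Witt group of plain forms is the classical Witt group of linking forms, which is a torsion group.
\end{proof}

For a prime $P\not\cong-P$, let $m_P\colon\cW(E)\to\Z$ be the corresponding coordinate. It takes the value $\pm1$ on $\pm P$ and vanishes on plain forms and on all other primes.

We turn to the forms that arise from cables. For $f\in E_0$ and $m\in\Z$, put
$$\hat f(m)=-i\sum_\theta f(\theta)e(-m\theta).$$
For an integer $u>0$, the $m$th coefficient of $\theta\mapsto f(y+u\theta)$ is $u\hat f(m/u)e(my/u)$ if $u\mid m$, and is zero otherwise. If $f$ is $1/R$--periodic, then $\hat f(m)=0$ unless $R\mid m$.

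For coprime positive integers $p,q$, let $\beta_{p/q}\in E_0$ be supported on $\frac1q\Z/\Z$, with $\beta_{p/q}(kp/q)=2\saw{k/q}$. Summing a geometric series gives $\hat\beta_{p/q}(m)=\cot(\pi mp/q)$ when $q\nmid m$.

Let $R$ be a power of $r$. We write $P(R,u,f)$ for a decorated form on the group
$$\langle\eta_1,\dots,\eta_\ell\mid R\eta_i=0,\ \eta_1+\dots+\eta_\ell=0\rangle$$
in which $b(\eta_i,\eta_k)$ has the same value $c$ for all $i\neq k$, and
$$\tau(x)(\theta)=\sum_{i=1}^\ell\big(f(b(x,\eta_i)+u\theta)-f(u\theta)\big).$$
Every value of $b$ is a multiple of $c$, so $c$ has order $R$.

\begin{proposition}\label{cable}
Let $p,q\geq2$ be coprime.
\begin{itemize}
\item[(a)] $j_{T(p,q)}(\theta)=\beta_{1/pq}(\theta)-\beta_{p/q}(p\theta)-\beta_{q/p}(q\theta)$.
\item[(b)] Suppose that $p=\ell u$, and let $R$ be the $r$--part of $q$. For every knot $J$,
$$X_{\ell,r}(C_{p,q}(J))=P(R,u,j_J-\beta_{p/q}),$$
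and the value $c$ does not depend on $J$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $T=T(p,q)$, with meridian $\mu$. Its exterior is Seifert fibered with two exceptional fibers. These are the axis $\eta$, of order $q$ and homologous to $p\mu$, and a fiber $\zeta$, of order $p$ and homologous to $q\mu$. The fibration extends over $M(T)$.

Choose a pair of pants $B$ as in Theorem \ref{seifert} whose boundary curve on the surgery torus is a meridian. After reversing $B$ and changing $\epsilon$ if necessary, its boundary curves are homologous in their solid tori to $a\eta$, $a'\zeta$ and $-\mu$. Their sum is null-homologous, so $ap+a'q=1$. Therefore $j_T$ is supported on $\frac1{pq}\Z/\Z$, and
$$j_T(k/pq)=2\epsilon\big(\saw{ak/q}+\saw{a'k/p}-\saw{k/pq}\big).$$
For $k=1$ the bracket is $1/2$, so $\epsilon=-1$. This proves (a), which is a form of Litherland's formula \cite{lith1}.

For (b), Theorem \ref{sat}(c) reduces us to $J=U$, provided that the generators $\eta_i$ are the $r$--primary components of the lifts of $\eta$. The $\ell$--fold cover of the exterior of $T$ consists of $\ell$ solid tori around these lifts, each glued along an annulus to one solid torus around the preimage $\tilde\zeta$ of $\zeta$. Its homology is $\langle\eta_i,\tilde\zeta\mid q\eta_i=u\tilde\zeta\rangle$. By transfer, $\tilde\zeta=q\tilde\mu$ and $\sum\eta_i=p\tilde\mu$, where $\tilde\mu$ is the preimage of $\mu$. Killing $\tilde\mu$ gives
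$$H_1(\Sigma_\ell(T))=\langle\eta_1,\dots,\eta_\ell\mid q\eta_i=0,\ \eta_1+\dots+\eta_\ell=0\rangle.$$
For $i\neq k$, the rational linking number of $\eta_i$ and $\eta_k$ is $q^{-2}$ times that of two regular fibers. So the group and the form are as claimed.

Now apply Theorem \ref{seifert} to $M_\ell(T)$, the preimage of $B$, and $\chi=\lk(x,\cdot)$. We have $\chi(h)=0$ and $\phi(h)=qu$. The boundary curves represent $a\eta_1,\dots,a\eta_\ell$, $a'\tilde\zeta$ and $-\tilde\mu$. The character $\chi$ vanishes on the last two, so their terms cancel in $\tau_T(x)$. The curve $a\eta_i$ contributes $-\beta_{p/q}(\chi(\eta_i)+u\theta)+\beta_{p/q}(u\theta)$, as required.
\end{proof}

\begin{proposition}\label{model}
Suppose that $R,R'>1$ and that $\hat f(1)$ and $\hat f'(1)$ are nonzero.
\begin{itemize}
\item[(a)] The form $P(R,u,f)$ is prime.
\item[(b)] If $P(R,u,f)\cong\pm P(R',u',f')$, then $R=R'$, $u=u'$, $c=\pm c'$, and $f\mp f'$ is $1/R$--periodic.
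\end{itemize}
\end{proposition}

\begin{proof}
The $u$th coefficient of $\tau(x)$ is $u\hat f(1)\sum_i\big(e(b(x,\eta_i))-1\big)$. The $\eta_i$ are distinct and nonzero, since $r\neq\ell$. So for $\xi\neq0$, the $u$th coefficient of $w(\xi)$ is $u\hat f(1)$ if $\xi$ is one of the $\eta_i$, and is zero otherwise. These coefficients cannot cancel within a coset. By \eqref{criterion}, a reducing subgroup is orthogonal to every $\eta_i$, and is therefore zero. The $\eta_i$ lie in the support, generate the group, and are mutually adjacent. Every other nonzero element pairs nontrivially with one of them. This proves (a).

For (b), $R$ is the exponent of the group. Let $f^\circ$ be $f$ minus its average over translations by $\frac1R\Z/\Z$. The mean of $\tau$ over the group is $\theta\mapsto-\ell f^\circ(u\theta)$. The least positive index at which this mean has a nonzero coefficient is $u$. Thus the form determines $u$ and $f^\circ$. It also determines the set $\{\eta_i\}$, by the previous paragraph, and hence $c$. Negating the form negates $f^\circ$ and $c$.
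\end{proof}

For $K\in\cL$, put $f_K=j_{K_2}-\beta_{p_1/q_1}$ and $N(K)=p_1q_1$. Set $N(U)=2$. Theorem \ref{sat}(a) and Proposition \ref{cable}(a) give
\begin{equation}\label{low}
\hat\jmath_K(m)=\cot\frac{\pi m}{N(K)}\quad(0<m<p_1),\qquad
\hat\jmath_K(p_1)=\cot\frac{\pi p_1}{N(K)}+p_1\hat f_K(1).
\end{equation}
The formula for $m=1$ holds for the unknot as well. Hence
\begin{equation}\label{nonzero}
\hat f_K(1)=\cot\frac{\pi}{N(K_2)}-\cot\frac{\pi p_1}{q_1}\neq0,
\end{equation}
because $p_1/q_1\in(0,1)$ is in lowest terms and $p_1\geq2$.

\begin{lemma}\label{period}
Let $K,J\in\cL$ be given by distinct sequences $(p_i,q_i)$ and $(p_i',q_i')$ with the same outermost pair. Suppose that $f_K-f_J$ is $1/R$--periodic, where $R\nmid p_2\cdots p_n$. Then at the first index $i$ where the sequences differ, both are defined and $p_i'<p_i$.
\end{lemma}

\begin{proof}
Let $v=p_2\cdots p_{i-1}$ and $\delta=j_{K_i}-j_{J_i}$. By Theorem \ref{sat}(a), $(f_K-f_J)(\theta)=\delta(v\theta)$. So $\hat\delta(m)=0$ whenever $R\nmid vm$. Taking $m=1$ gives $N(K_i)=N(J_i)$. Thus neither $K_i$ nor $J_i$ is trivial, and $p_i\neq p_i'$. Taking $m=p_i$ gives $\hat\delta(p_i)=0$. If $p_i<p_i'$, this contradicts \eqref{low} and \eqref{nonzero}.
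\end{proof}

We can now assemble the homomorphisms.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $K\in\cL$, and write $(p,q)=(p_1,q_1)$ and $v=p_2\cdots p_n$. We claim that $q>\lcm(2,v)$. This is clear if $n=1$. Otherwise \eqref{genus} gives $2g(K_2)\geq v$ by induction, and \eqref{lspace} with $\gcd(p,q)=1$ gives $q>2(2g(K_2)-1)$. The last quantity is at least $v$ if $v$ is even, and at least $2v$ if $v$ is odd. This proves the claim.

We may therefore choose a prime $r$ for which the $r$--part $R$ of $q$ satisfies
$$R>2,\qquad R\nmid v.$$
Choose also a prime $\ell\mid p$. By Propositions \ref{cable} and \ref{model} and Equation \eqref{nonzero}, the form $P_K=X_{\ell,r}(K)=P(R,p/\ell,f_K)$ is prime. It is not isomorphic to its negative, since $c$ has order $R>2$. So we have a homomorphism
$$\psi_K=m_{P_K}\circ X_{\ell,r}\colon\cC\to\Z,\qquad\psi_K(K)=1.$$

The form $\pm P_K$ determines $q$. To see this, suppose that $f+\beta_{a/d}$ is integer-valued and $R\mid d$. Since $2\saw y\equiv2y\pmod{\Z}$ and $R>2$,
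\begin{equation}\label{denominator}
\{y\mid f(y+1/R)-f(y)\notin\Z\}=\tfrac1d\Z/\Z.
\end{equation}
The set on the left is unchanged if we negate $f$ or add a $1/R$--periodic function. So Proposition \ref{model}(b) recovers $d$ from the form.

Next let $J\in\cL$ have pairs $(p_i',q_i')$, and put $v_i=p_1'\cdots p_{i-1}'$. Recall that $\Sigma_\ell(T(p_i',q_i'))$ is a homology sphere if $\ell\nmid p_i'q_i'$. Apply Theorem \ref{sat}(b) and Proposition \ref{cable}(b) from the outside in, using $T(p_i',q_i')=T(q_i',p_i')$ when $\ell\mid q_i'$. This expresses $X_{\ell,r}(J)$ as a sum of forms of two kinds:
\begin{enumerate}
\item $P(R',v_ip_i'/\ell,f_{J_i})$, where $\ell\mid p_i'$ and $R'$ is the $r$--part of $q_i'$;
\item $P(R',v_iq_i'/\ell,-\beta_{q_i'/p_i'})$, where $\ell\mid q_i'$ and $R'$ is the $r$--part of $p_i'$.
\end{enumerate}
Such a form is zero if $R'=1$, and it is plain if it is of the second kind with $p_i'=2$. In all other cases it is prime.

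Suppose that $\psi_K(J)\neq0$ and $J\neq K$. Then one of these summands is isomorphic to $\pm P_K$. If it is of the second kind, Proposition \ref{model}(b) and \eqref{denominator} give $v_iq_i'=p$ and $p_i'=q$. This is impossible, since $p<q$ and $p_i'<q_i'$. So it is of the first kind, with $v_ip_i'=p$ and $q_i'=q$.

If $i>1$, then $q>p\geq4$. By \eqref{genus} and \eqref{lspace}, $q'_{k-1}\geq2(q_k'-2)$ for each $k>1$, and this exceeds $q_k'$ when $q_k'>4$. Hence $q_1'>q$.

If $i=1$, then $J$ and $K$ have the same outermost pair, and so the same value of $c$. The sign must therefore be positive, and $f_K-f_J$ is $1/R$--periodic. By Lemma \ref{period}, $(p_1',p_2',\dots)$ is lexicographically smaller than $(p_1,p_2,\dots)$.

Order $\cL$ by increasing $q_1$, then by decreasing lexicographic order of $(p_1,p_2,\dots)$, breaking ties arbitrarily. By \eqref{genus} and \eqref{lspace}, only finitely many elements of $\cL$ have a given $q_1$, so each element has finitely many predecessors. We have shown that $\psi_K(J)=0$ whenever $J$ precedes $K$.

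Now let $J$ be an arbitrary knot. If $\psi_K(J)\neq0$, then the group of $P_K$, which needs $\ell-1$ generators, is a subquotient of $H_1(\Sigma_\ell(J))$. So $\ell\leq2g(J)+1$, and $r$ divides the order of $H_1(\Sigma_\ell(J))$. This leaves finitely many pairs $(\ell,r)$, each contributing finitely many prime factors. Since $\pm P_K$ determines $q_1$, only finitely many $K$ occur.

The $\psi_K$ thus define a homomorphism $\Psi\colon\cC\to\bigoplus_{\cL}\Z$. Let $\iota\colon\bigoplus_{\cL}\Z\to\cC$ be the natural map. The composite $\Psi\iota$ is triangular with diagonal entries $1$, so it is invertible. The coordinates of $(\Psi\iota)^{-1}\Psi$ are the required homomorphisms $\varphi_K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algslice}]
Let $T=T(2,3)$. For odd $q\geq15$, consider
$$H_q=C_{2,q}(T)\,\#\,{-T(2,q)}\,\#\,{-C_{2,13}(T)}\,\#\,T(2,13).$$
The algebraic concordance class of $C_{2,q}(T)\,\#\,{-T(2,q)}$ does not depend on $q$, so $H_q$ is algebraically slice \cite{lm,hkl}. Replacing each $C_{2,q}(T)$, $q\geq15$, by $H_q$ gives another basis of the summand in Theorem \ref{main}. Hence the $H_q$ form a basis of a direct summand of $\cC$.
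\end{proof}

\begin{example}
Take $K=C_{2,13}(T)$ and $(\ell,r)=(2,13)$. The forms of $K$ and $T(2,13)$ are primes on $\Z/13$. Their coefficients $\hat f(1)$ are $\sqrt3-\cot(2\pi/13)$ and $-\cot(2\pi/13)$, so they differ even up to sign. The forms of $C_{2,15}(T)$ and $T(2,15)$ are zero. Thus $\psi_K(H_{15})=-1$, and the algebraically slice knot $H_{15}$ is not concordant to a proper multiple of any knot.
\end{example}

\section{Further into the concordance group}\label{sec:deep}

To prove Theorem \ref{deep}, we use the free group obtained at one level of a tower of covers to decorate the form at the level below. Signatures of such towers come from Cha \cite{cha} and Cha--Orr \cite{chaorr}. The examples follow the construction of Cochran and Teichner \cite{ct}.

Fix a prime $r\geq7$, and identify $\F=\Z/r$ with $\frac1r\Z/\Z$. In this section, manifolds are compact, oriented, possibly disconnected, and equipped with a map to $S^1$, whose class is $\phi$. Covers inherit this map by composition. Let $\tilde Y$ be the induced $\Z$--cover of $Y$, with deck transformation $t$, and let $Y_n=\tilde Y/t^n$. Call $Y$ \emph{tame} if $H_*(\tilde Y;\F)$ is finite. We use the following standard facts; see \cite{milnor} and \cite[Lemma 4]{cg}.
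\begin{itemize}
\item Zero surgeries and slice disk exteriors are tame. So is the usual cobordism from $M(K)\sqcup M(J)$ to $M(K\#J)$, which is homotopy equivalent to $M(K)\cup_{S^1}M(J)$.
\item If $Y$ is tame, so are $Y_n$ and every $\Z/r$--cover of $Y$. For $x\in H^1(Y;\F)$, the complex homology of $Y$ twisted by $x+\theta\phi$ vanishes for all but finitely many $\theta$.
\item If $Y$ is a closed tame $3$--manifold, the cup product is a nonsingular skew-symmetric form on $H^1(\tilde Y;\F)$. If $Y=\partial Z$ with $Z$ tame, the image of $H^1(\tilde Z;\F)$ is a metabolizer.
\end{itemize}
By the Wang sequence, $H^1(\tilde Y;\F)$ is the direct limit of the groups $H^1(Y_n;\F)$ when $Y$ is tame. Given $x\in H^1(\tilde Y;\F)$, we take $n$ sufficiently divisible, represent $x$ by $x_n\in H^1(Y_n;\F)$, and let $Y_{n,x}\to Y_n$ be the associated $\Z/r$--cover.

A \emph{tame invariant} is a function $\Phi$ from closed tame $3$--manifolds to a free abelian group that is additive under disjoint union, vanishes on boundaries of tame $4$--manifolds, and satisfies $\Phi(Y_n)=n\Phi(Y)$. By the first fact, $K\mapsto\Phi(M(K))$ is then a homomorphism on $\cC$.

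Our first decoration is
\begin{equation}\label{tauone}
\tau_1(x)=\frac1n\int_0^1\big(\rho(Y_n,x_n+\theta\phi)-\rho(Y_n,\theta\phi)\big)\,d\theta.
\end{equation}
It does not depend on $n$, because $\rho(Y_{nm},\alpha)$ differs from $\sum_{a=0}^{m-1}\rho(Y_n,\alpha+a\phi/nm)$ by a constant independent of $\alpha$.

\begin{proposition}\label{tower}
There are tame invariants $\Phi_1,\Phi_2,\dots$ with the following property. Suppose that $\Phi_k(Y)=0$. After replacing $Y$ by a positive number of copies of itself, there is a metabolizer $L\subset H^1(\tilde Y;\F)$ such that every $x\in L$ satisfies $\tau_1(x)=0$ if $k=1$, and $\Phi_{k-1}(Y_{n,x})=0$ if $k>1$.
\end{proposition}

\begin{proof}
Let $\Phi_1(Y)$ be the class of $(H^1(\tilde Y;\F),\cup,\tau_1)$ in $A_1=\cW(\C)/\text{torsion}$. Given a tame invariant $\Phi_{k-1}$ with values in $A_{k-1}$, define
$$\tau_k(x)=\tfrac1n\Phi_{k-1}(Y_{n,x})-r\,\Phi_{k-1}(Y)\in A_{k-1}\otimes\C.$$
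Then $\tau_k(0)=0$. Since $(Y_{n,x})_{nm}$ consists of $n$ copies of $Y_{nm,x}$, the definition does not depend on $n$. Set
$$\Phi_k(Y)=\big(\Phi_{k-1}(Y),\,[H^1(\tilde Y;\F),\cup,\tau_k]\big)\in A_k=A_{k-1}\oplus\big(\cW(A_{k-1}\otimes\C)/\text{torsion}\big).$$

Each $A_k$ is free by Corollary \ref{structure}, and each $\Phi_k$ is additive. The form of $Y_m$ is the sum of $m$ copies of the form of $Y$, since $(Y_m)_n$ consists of $m$ copies of $Y_n$ when $m\mid n$. Now suppose that $Y=\partial Z$ with $Z$ tame, and that $x$ extends over $\tilde Z$. For almost all $\theta$, both terms in the integrand of \eqref{tauone} equal $-\sign Z_n$, so $\tau_1(x)=0$. For $k>1$ we have $Y_{n,x}=\partial Z_{n,x}$, so $\tau_k(x)=0$. The forms of $Y$ are therefore metabolic, and $\Phi_k$ is a tame invariant.

Finally, if $\Phi_k(Y)=0$, then the form decorated by $\tau_k$ has a metabolic multiple. For $k>1$ we also have $\Phi_{k-1}(Y)=0$. The stated property follows.
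\end{proof}

Let $Q$ be the square knot, and let $\pi$ be its group. Then $Q$ is slice, and $M(Q)$ fibers with fiber a closed surface $F$ of genus two. Put $G=\pi_1(F)$. The derived subgroup $\pi^{(k)}$ maps onto $G^{(k-1)}$.

A connected cover $F'\to F$ has \emph{level $i$} if it is a composite of at most $i$ connected $\Z/r$--covers. In that case $G^{(i)}\subset\pi_1(F')$. Let $D_i(F')$ be the image of $G^{(i)}$ in $H_1(F';\F)$. Call $F'$ \emph{$i$--rich} if the intersection form has rank at least $4$ on $D_i(F')$. For example, $F$ is $0$--rich.

\begin{lemma}\label{rich}
If $F'$ is $i$--rich and $x\in H^1(F';\F)$ is nonzero on $D_i(F')$, then the $\Z/r$--cover $F''$ determined by $x$ is $(i+1)$--rich.
\end{lemma}

\begin{proof}
Choose $\gamma\in G^{(i)}$ with $x(\gamma)\neq0$, and let $s$ be the deck transformation that it induces. The intersection form has rank at least $2$ on $D_i(F')\cap\ker x$. So there are $a,b\in G^{(i)}\cap\ker x$ with $a\cdot b\neq0$. Let $\tilde a$ and $\tilde b$ be their lifts. The subspace $D_{i+1}(F'')$ is $s$--invariant. It contains the classes $(s-1)\tilde a$ and $(s-1)\tilde b$ of $[\gamma,a]$ and $[\gamma,b]$.

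The equivariant intersection number of $\tilde a$ and $\tilde b$ has augmentation $a\cdot b$, so it is a unit in the local ring $\F[s]/(s^r-1)=\F[s]/(s-1)^r$. That of $(s-1)\tilde a$ and $(s-1)\tilde b$ is therefore a unit times $(s-1)^2$. Hence the ordinary pairing between the submodules that they generate has rank $r-2\geq4$.
\end{proof}

Let $\eta$ be an unlink in $S^3$, disjoint from $Q$, whose components lie in $\pi^{(k)}$. Let $Q(\eta,J)$ be the result of infecting $Q$ by $J$ along each component. This knot lies in $\cF_k$ if $J$ has Arf invariant zero \cite{cot2,ct}.

\begin{proposition}\label{detect}
Fix $k\geq1$ and $r\geq7$.
\begin{itemize}
\item[(a)] If $\sigma_J(a/r)=0$ for all integers $a$, then $\Phi_k(M(Q(\eta,J)))=0$ for every such $\eta$.
\item[(b)] There is an $\eta$ such that $\Phi_k(M(Q(\eta,J)))\neq0$ whenever $\bar\sigma=\frac1r\sum_{a=0}^{r-1}\sigma_J(a/r)$ is sufficiently large.
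\end{itemize}
\end{proposition}

\begin{proof}
Collapsing the exteriors of $J$ to solid tori gives a degree one map $M(Q(\eta,J))\to M(Q)$. The components of $\eta$ lift homeomorphically to all covers of level at most $k-1$. So this map identifies all the covers, cohomology groups and cup products in the definition of $\Phi_k$. By \eqref{infect}, the decoration $\tau_1(x)$ of such a cover $Y$ changes by
\begin{equation}\label{change}
\frac1n\sum_{\tilde\eta}\sigma_J(x(\tilde\eta)),
\end{equation}
where $\tilde\eta$ runs over the lifts to $Y_n$ of the components of $\eta$. This proves (a), since $Q$ is slice.

For (b), let $G_0$ be the intersection of all subgroups of $G$ of index at most $r^k$. It is characteristic and has finite index. Choose $\eta$ so that its components generate $G^{(k-1)}$ modulo $G_0$; crossing changes make it an unlink. For every cover $F'$ of level $k-1$, the lifts of each translate $t^j\eta$ then span $D_{k-1}(F')$.

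Suppose that $\Phi_k(M(Q(\eta,J)))=0$. For $0\leq i\leq k-1$ we construct a finite cover $Y^i$ of $M(Q(\eta,J))$ with the following properties:
\begin{itemize}
\item $\Phi_{k-i}(Y^i)=0$;
\item the components of $\tilde Y^i$ correspond to covers of $F$ of level $i$, and a proportion at least $(2r)^{-i}$ of them are $i$--rich.
\end{itemize}
Start with $Y^0=M(Q(\eta,J))$. Given $Y^i$, replace it by a multiple and take the metabolizer $L$ from Proposition \ref{tower}. The annihilator of $L$ in homology is isotropic. So $L$ does not vanish on $D_i(F')$ for any rich component $F'$. By averaging over $L$, some $x\in L$ is nonzero on $D_i(F')$ for at least half of the rich components. If $i<k-1$, take $Y^{i+1}=(Y^i)_{n,x}$. Its $\Z$--cover consists of $n$ copies of a $\Z/r$--cover of $\tilde Y^i$, so Lemma \ref{rich} gives the required proportion.

At $i=k-1$ we obtain a metabolizer $L$ on which $\tau_1$ vanishes. We estimate the mean of $\tau_1$ over $L$, one component $F'$ at a time.

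Before infection, the contribution of $F'$ depends only on the cover $F'\to F$ and on the restriction of $x$. Indeed, two finite covers of $M(Q)$ with the same fiber subgroup have a common cyclic cover. There are finitely many possibilities, so this contribution is at least $-B$, for a constant $B$ independent of $J$.

In \eqref{change}, each $x(\tilde\eta)$ is either identically zero on $L$ or uniformly distributed. So $\sigma_J(x(\tilde\eta))$ has mean $0$ or $\bar\sigma$. If $F'$ is rich, the second case occurs for some lift to $F'$ of each of the $n$ translates $t^j\eta$. Thus, for $\bar\sigma>0$, the mean of $\tau_1$ per component is at least $(2r)^{1-k}\bar\sigma-B$. This is positive for large $\bar\sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deep}]
A knot $T_m$ with Seifert matrix $\left(\begin{smallmatrix}1&1\\0&m\end{smallmatrix}\right)$, $m\geq1$, has signature $2$ on an interval $(\theta_m,1-\theta_m)$ and $0$ outside its closure, where $\theta_m$ decreases to $0$. Starting from $r_0=5$, choose integers $m_i,m_i'$ and primes $r_i$ so that
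$$\theta_{m_i'}<1/r_i<\theta_{m_i}<1/r_{i-1}.$$
Let $J_i$ be a positive even multiple of $T_{m_i'}\,\#\,{-T_{m_i}}$. Its signature function is nonnegative, is positive at $1/r_i$, and vanishes at all multiples of $1/r_j$ for $j<i$.

Write $\Phi^{(i)}$ for the homomorphism on $\cC$ given by $\Phi_k$ and the prime $r_i$. If the multiple is large enough, Proposition \ref{detect} provides a knot $Q_i\in\cF_k$, obtained by infection with $J_i$, such that $\Phi^{(i)}(Q_i)\neq0$ and $\Phi^{(j)}(Q_i)=0$ for $j<i$. So the $Q_i$ have independent images under the product of the $\Phi^{(i)}$.

The image of $\cC$ under this product is a countable subgroup of a product of copies of $\Z$, and is therefore free \cite{specker}. The image of $\cF_k$ is then free of infinite rank, and a surjection onto a free abelian group splits.
\end{proof}

\end{document}
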